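\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\M{\mathcal{M}}
\newcommand\E{\mathcal{E}}
\newcommand\B{\mathcal{B}}
\newcommand\T{\mathbb{T}}
\newcommand\fM{\mathfrak{M}}
\newcommand\one{\mathbf{1}}
\allowdisplaybreaks

\begin{document}

\title[Functional calculus without doubling or contractivity]{Functional calculus of operators with heat kernel bounds without doubling or contractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a non-negative self-adjoint operator with a positive semigroup on an arbitrary $\sigma$-finite measure space, and let $L$ be a non-negative self-adjoint operator whose heat kernel is dominated by that of $H$. We prove that if $e^{-tH}$ is uniformly bounded on $L^{p_0}$ for some $1\le p_0<2$, then $L$ has a bounded holomorphic functional calculus of angle less than $\pi/2$ on $L^p$ for all $p_0<p<p_0'$, and its heat maximal operator is bounded there. No metric, doubling condition or contractivity on $L^p$ is assumed. The result applies to Schr\"odinger operators with potentials of either sign on every complete Riemannian manifold. The range is sharp: even the weak type $(p_0,p_0)$ estimates can fail. The same examples show that a positive bounded analytic semigroup on $L^p$, $p\ne2$, need not have maximal regularity.
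\end{abstract}

\maketitle

\section{Introduction}

Bounded functions of a differential operator are basic examples of singular integrals. Their $L^p$ theory leads to maximal regularity, to square function estimates and to Sobolev spaces adapted to the operator.

Let $(X,\mu)$ be a $\sigma$-finite measure space and $L$ a non-negative self-adjoint operator on $L^2(X)$. Put $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$. For a bounded holomorphic function $\fM$ on $\Sigma_\theta$ we define $\fM(L)$ by the spectral theorem, with $\fM(0)=0$. We say that $L$ has a bounded $H^\infty(\Sigma_\theta)$ calculus on $L^p$ if
\begin{equation}\label{calc}
\|\fM(L)f\|_p\le C\|\fM\|_{H^\infty(\Sigma_\theta)}\|f\|_p,\qquad f\in L^2\cap L^p.
\end{equation}
When $\theta<\pi/2$, this implies
\begin{equation}\label{bdd}
\sup_{t>0}\|e^{-tL}\|_{p\to p}<\infty .
\end{equation}
The classical results in the opposite direction rest on one of two conditions.

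$\bullet$ Doubling: $X$ is a doubling metric measure space, or a subset of one, and the semigroup satisfies Gaussian or Poisson bounds, or $L^{p_0}$--$L^2$ off-diagonal bounds. Then \eqref{calc} follows from the theory of singular integrals with non-smooth kernels \cite{DR,DMc,BK}. For elliptic operators on $\mathbb R^n$, the exponents for which \eqref{calc} and \eqref{bdd} hold agree up to endpoints \cite{Au}.

$\bullet$ Contractivity: the supremum in \eqref{bdd} is at most $1$, and the semigroup is positive or is contractive for all $p$. Then no geometry is needed \cite{St,Co,Du,CD}.

Both conditions have been examined closely.

$\bullet$ Non-doubling spaces: Calder\'on--Zygmund theory for smooth kernels was extended to such spaces in \cite{NTV,To}. For non-smooth kernels, Bui, Duong, Li and Wick \cite{BDLW} proved weak type $(1,1)$ estimates for multipliers of operators whose heat kernels are dominated by that of the Laplacian on a manifold with two ends. They pointed out that their proof uses kernel bounds and no contraction property, and expected it to extend to other non-doubling spaces. More recently, obstacle problems have given weak type $(1,1)$ estimates with no geometric assumptions \cite{OSS,CJLL,Ou,BHV}. That method relies on contractivity in $L^1$.

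$\bullet$ Non-contractive semigroups: a bounded analytic semigroup on $L^p$ need not have maximal regularity \cite{KL}. Fackler \cite{F1} showed that maximal regularity on $L^2$ does not extrapolate to the other exponents for which the semigroup is bounded analytic. He also found positive counterexamples on $\ell^p(\ell^q)$, $p\neq q$ \cite{F2}. To our knowledge, the case of positive semigroups on $L^p$ has remained open; see \cite{F2,F3}.

This leaves the question whether heat kernel bounds alone give a functional calculus, when neither condition is available. The model is a Schr\"odinger operator whose potential has a negative part, on a non-doubling manifold. Its semigroup is positive, and is typically bounded on a larger range of $L^p$ spaces than the range on which it is contractive \cite{LSV}. We answer the question for the following class.

\begin{definition}\label{def}
Let $H$ be a non-negative self-adjoint operator on $L^2(X)$ whose semigroup is positive, that is, $e^{-tH}f\ge0$ whenever $f\ge0$. A non-negative self-adjoint operator $L$ on $L^2(X;\mathbb C^d)$ has a \emph{heat kernel bound with respect to $H$} if there are $C_0,\alpha>0$ such that
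$$|e^{-tL}f|\le C_0\,e^{-\alpha tH}|f|\quad\text{a.e.},\qquad t>0,\ f\in L^2(X;\mathbb C^d).$$
\end{definition}

\begin{remark}
(a) The setting of \cite{BDLW} is the case where $H$ is the Laplacian on $\mathbb R^m\sharp\mathcal R^n$.

(b) Let $M$ be any complete Riemannian manifold and $\Delta\ge0$ its Laplacian. Let $V\in L^1_{\rm loc}(M)$ be real, with $V_-$ form bounded relative to $\Delta+V_+$ with bound less than $1$, and suppose $H=\Delta+V\ge0$. Then $e^{-tH}$ is positive. We may take $L=H$, or $L=\Delta+W$ with $V\le W\in L^1_{\rm loc}$. If ${\rm Ric}\ge V$, we may also take the Hodge Laplacian on one-forms \cite{HSU}, written in a measurable orthonormal frame.

(c) The definition requires no regularity of the kernels, nor even their existence.
\end{remark}

We can now state the main result.

\begin{theorem}\label{main}
Let $L$ have a heat kernel bound with respect to $H$. Suppose that
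$$K:=\sup_{t>0}\|e^{-tH}\|_{p_0\to p_0}<\infty\quad\text{for some }1\le p_0<2 .$$
Let $p_0<p<p_0'$ and
$$\frac\pi2\cdot\frac{|1/p-1/2|}{1/p_0-1/2}<\theta<\pi .$$
Then $L$ has a bounded $H^\infty(\Sigma_\theta)$ calculus on $L^p$, and
$$\Big\|\sup_{t>0}|e^{-tL}f|\Big\|_p\le C\|f\|_p .$$
The constants depend only on $p_0,p,\theta,K$ and $C_0$.
\end{theorem}

The endpoints cannot be included, and self-adjointness cannot simply be dropped.

\begin{theorem}\label{sharp}
{\rm (i)} Let $1\le p_0<2$. There are a countable measure space and a non-negative self-adjoint operator $H$ with positive semigroup such that $e^{-zH}$ is uniformly bounded on $L^{p_0}$ for $z\in\Sigma_\theta$, for every $\theta<\pi/2$, but neither the heat maximal operator nor any $H^{is}$, $s\in\mathbb R\setminus\{0\}$, is of weak type $(p_0,p_0)$. If $p_0>1$, then $H$ fails to have maximal regularity on $L^{p_0}$ and on $L^{p_0'}$.

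{\rm (ii)} There is a non-self-adjoint generator whose semigroup is positive and uniformly bounded on $\ell^1$ and $\ell^\infty$ in each of these sectors, but whose maximal operator and imaginary powers of non-zero order are unbounded on $\ell^2$.
\end{theorem}

\begin{remark}
(a) We may take $\theta<\pi/2$ in Theorem \ref{main}, so $L$ has maximal regularity and square function estimates on $L^p$; see \cite{KW}. We do not claim that the angle is optimal. The theorem covers the Laplace transform type multipliers of $\sqrt L$ studied in \cite{BDLW}. Taking $L=H$, we find that for every self-adjoint positive semigroup, \eqref{calc} with some $\theta<\pi/2$ holds throughout the interior of the interval where \eqref{bdd} holds.

(b) Theorem \ref{sharp} answers the question on positive semigroups in the negative for every $p\in(1,\infty)\setminus\{2\}$. With $p_0=1$, it shows that the weak type $(1,1)$ theorem of \cite{BDLW} does not follow from positivity and $L^1$ boundedness of the dominating semigroup alone.

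(c) The proof of Theorem \ref{main} has two main elements.

(i) A ground state transform turns the problem into a weighted estimate for a sub-Markovian semigroup. We reduce this to an inequality between two sets (Theorem \ref{twoset}): if the resolvents from $E$ to $F$ have norm at most $\delta$ at every scale, then the multipliers from $E$ to $F$ have norm at most $C_\gamma\delta^{1-\gamma}$. The resulting weighted theorem (Theorem \ref{weighted}) has a power bump, in the spirit of Neugebauer \cite{Ne}. A weighted $L^2$ calculus under a pointwise semigroup $A_2$ condition was obtained in \cite{DKP}.

(ii) In place of Calder\'on--Zygmund cubes we use sets called cores, defined by the resolvent alone. The notion is borrowed from graph theory \cite{Se}. We also use Maz'ya's truncation method \cite{Ma} and the device of major subsets from time-frequency analysis \cite{Th}.
\end{remark}

\section{Resolvents and a decomposition of sets}

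In this section $(X,\nu)$ is $\sigma$-finite and $A$ is a non-negative self-adjoint operator on $L^2(\nu)$. Its semigroup is assumed to be sub-Markovian: $0\le f\le1$ implies $0\le e^{-tA}f\le1$. Let $\E$ be the form of $A$, write $\E(u)=\E(u,u)$, and put
$$R_t=(1+tA)^{-1},\qquad \E_t(u,v)=\langle u,v\rangle+t\E(u,v).$$
Thus $\E_t(R_tf,v)=\langle f,v\rangle$. Inequalities between functions hold almost everywhere. We recall the following standard facts.

\begin{thmA}[{\cite[Chapter I]{BH}}]
The operator $R_t$ is positive and contractive on $L^p(\nu)$ for $1\le p\le\infty$. Let $u\in D(\E)$ be real, and let $\psi_1,\psi_2$ be non-decreasing Lipschitz functions vanishing at $0$. Then $\psi_i(u)\in D(\E)$ and $\E(\psi_1(u),\psi_2(u))\ge0$.
\end{thmA}

If such a function $\psi$ has Lipschitz constant $\ell$, then $r\mapsto\ell r-\psi(r)$ is of the same kind. Hence
\begin{equation}\label{lip}
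\E(\psi(u))\le\ell\,\E(u,\psi(u))\le\ell^2\E(u).
\end{equation}
We shall also use the maximum principle: for $0\le g\in L^2$ and $c>0$,
\begin{equation}\label{maxp}
R_tg\le c\ \text{ on }\{g>0\}\quad\Longrightarrow\quad R_tg\le c\ \text{ on }X.
\end{equation}
Indeed, $v=(R_tg-c)_+$ satisfies $\|v\|_2^2\le\E_t(R_tg,v)=\langle g,v\rangle=0$.

\begin{definition}
Let $t,\lambda>0$. A set $S$ of finite measure is a \emph{$(t,\lambda)$-core} if $R_t\one_S\ge\lambda$ on $S$. Its \emph{halo} is $\widetilde S=\{R_t\one_S>\lambda/2\}$.
\end{definition}

Inside a set of finite measure, a countable union of $(t,\lambda)$-cores is again one. So there is a $(t,\lambda)$-core of maximal measure in that set, possibly empty. Our first lemma says that at small times little mass leaves the halo.

\begin{lemma}\label{halo}
If $S$ is an $(s,\lambda)$-core and $t>0$, then
$$\int_{X\setminus\widetilde S}R_t\one_S\,d\nu\le3\lambda^{-3/2}(t/s)^{1/2}\nu(S).$$
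\end{lemma}

\begin{proof}
Put $h=R_s\one_S$ and $\chi=\min\{(2h/\lambda-1)_+,1\}$. Then $\one_S\le\chi\le\one_{\widetilde S}$ and $\nu(\widetilde S)\le2\nu(S)/\lambda$. By \eqref{lip}, $\E(\chi)\le4\lambda^{-2}\E(h)\le4\lambda^{-2}s^{-1}\nu(S)$. Since $\int R_t\chi\le\int\chi$ and $\|\chi-R_t\chi\|_2^2\le t\E(\chi)$, we get
$$\int_{X\setminus\widetilde S}R_t\one_S\le\int_{X\setminus\widetilde S}R_t\chi\le\int_{\widetilde S}(\chi-R_t\chi)\le\nu(\widetilde S)^{1/2}\big(t\E(\chi)\big)^{1/2}.$$
The result follows.
\end{proof}

Next, a set without cores supports a Hardy inequality.

\begin{lemma}\label{hardy}
Suppose that $\nu(Y)<\infty$ and that every $(t,\lambda)$-core in $Y$ is null. Then
$$\int_Y\chi^2\,d\nu\le32\lambda\,\E_t(\chi),\qquad0\le\chi\in D(\E).$$
\end{lemma}

\begin{proof}
Let $Z\subset Y$. Put $Z_0=Z$ and $Z_{n+1}=Z_n\cap\{R_t\one_{Z_n}\ge\lambda\}$. By monotone convergence $\bigcap_nZ_n$ is a core, so it is null. By the symmetry of $R_t$,
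$$\langle R_t\one_Z,\one_Z\rangle\le2\sum_n\langle R_t\one_{Z_n},\one_{Z_n\setminus Z_{n+1}}\rangle\le2\lambda\nu(Z).$$
For $j\in\mathbb Z$ let $\chi_j=\min\{(\chi-2^j)_+,2^j\}$ and $W_j=Y\cap\{\chi\ge2^{j+1}\}$. Then
$$2^j\nu(W_j)=\langle\one_{W_j},\chi_j\rangle=\E_t(R_t\one_{W_j},\chi_j)\le\big(2\lambda\nu(W_j)\big)^{1/2}\E_t(\chi_j)^{1/2},$$
so $4^j\nu(W_j)\le2\lambda\E_t(\chi_j)$. Theorem A and \eqref{lip} give $\sum_j\E_t(\chi_j)\le\E_t(\chi)$. Finally, $\int_Y\chi^2\le\sum_j4^{j+2}\nu(W_j)$.
\end{proof}

From now on we fix a finite set of scales $\T=\{t_0,2t_0,4t_0,\dots,t_1\}$, where $t_0$ is a power of $2$. No constant will depend on $\T$. The next result is our substitute for the Calder\'on--Zygmund decomposition.

\begin{prop}\label{decomp}
Let $\nu(E)<\infty$, $\lambda>0$ and $\Lambda\ge128$. There are disjoint sets $S_s\subset E$, $s\in\T$, and a set $B\subset E$ with the following properties.

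{\rm (a)} Each $S_s$ is an $(s,\lambda)$-core.

{\rm (b)} With $Y_t=E\setminus\bigcup_{s\ge t}S_s$, we have $R_t\one_{Y_t\setminus B}\le\Lambda\lambda$ for every $t\in\T$.

{\rm (c)} $\nu(B)\le1280\,\Lambda^{-1}\nu(E)$.
\end{prop}

\begin{proof}
Starting from the largest scale, let $S_t$ be a $(t,\lambda)$-core of maximal measure in $E\setminus\bigcup_{s>t}S_s$. The sets $Y_t$ increase with $t$. By maximality, every $(t,\lambda)$-core in $Y_t$ is null.

We construct $B$ starting from the smallest scale. Put $a=\Lambda\lambda/2\ge64\lambda$ and $Y_{t_0/2}=G_{t_0/2}=\emptyset$. For $t\in\T$ define in turn
$$D_t=Y_t\setminus Y_{t/2},\qquad Z_t=G_{t/2}\cup D_t,\qquad u_t=R_t\one_{Z_t},$$
$$B_t=Z_t\cap\{u_t>2a\},\qquad G_t=Z_t\setminus B_t.$$
Let $B=\bigcup_tB_t$ and $g_t=\one_{G_t}$. Then $Y_t\setminus B\subset G_t\subset Z_t\subset Y_t$. Since $R_tg_t\le u_t\le2a$ on $G_t$, \eqref{maxp} gives $R_tg_t\le2a$ on $X$. This proves (b).

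To prove (c), put $\chi_t=\min\{(u_t/a-1)_+,1\}$, $x_t=t\E(\chi_t)$ and $J_t=\int_{Z_t}\chi_t^2$. By Theorem A,
$$J_t=\E_t(u_t,\chi_t^2)\ge\langle u_t,\chi_t^2\rangle\ge a\|\chi_t\|_2^2 .$$
Lemma \ref{hardy} now gives $J_t\le32\lambda(J_t/a+x_t)$. Therefore
\begin{equation}\label{Bt}
\nu(B_t)\le J_t\le64\lambda x_t .
\end{equation}
Put $e_t=t\E(R_tg_{t/2})$. We have $t\E(R_t\one_{D_t},\chi_t)=\langle\one_{D_t}-R_t\one_{D_t},\chi_t\rangle\le\nu(D_t)$. Hence \eqref{lip} yields
$$ax_t\le t\E(u_t,\chi_t)\le\nu(D_t)+(e_tx_t)^{1/2},$$
and so
\begin{equation}\label{xt}
x_t\le2a^{-1}\nu(D_t)+a^{-2}e_t .
\end{equation}
By the spectral theorem, $e_t\le2\langle(R_{t/2}-R_t)g_{t/2},g_{t/2}\rangle$. Summation by parts gives
$$\sum_{t\in\T}e_t\le2\sum_{t\in\T}\big(\langle R_tg_t,g_t\rangle-\langle R_tg_{t/2},g_{t/2}\rangle\big)=2\sum_{t\in\T}\langle R_t(g_t+g_{t/2}),g_t-g_{t/2}\rangle .$$
The identity $R_t=\frac12(I+R_t)R_{t/2}$ shows that $R_tg_{t/2}\le2a$. Thus $0\le R_t(g_t+g_{t/2})\le4a$, while $g_t-g_{t/2}\le\one_{D_t}$. The sets $D_t$ are disjoint, so $\sum_te_t\le8a\nu(E)$. By \eqref{xt}, $\sum_tx_t\le10\nu(E)/a$, and (c) follows from \eqref{Bt}.
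\end{proof}

Now let $L$ be a non-negative self-adjoint operator on $L^2(\nu;\mathbb C^d)$ with
\begin{equation}\label{dom}
|e^{-tL}f|\le C_0e^{-tA}|f|,\qquad t>0.
\end{equation}
Then $R^L_t=(1+tL)^{-1}$ satisfies $|R^L_tf|\le C_0R_t|f|$. Define the seminorms
$$[u]_t=\langle(R^L_t-R^L_{2t})u,u\rangle^{1/2},$$
and note that $\sum_t[u]_t^2\le\|u\|_2^2$. This estimate improves on sets of low density.

\begin{lemma}\label{bessel}
Let $(E_t)_{t\in\T}$ be increasing sets with $R_t\one_{E_t}\le a$. If $f\in L^1$ and $|f|\le1$, then
$$\sum_{t\in\T}[f\one_{E_t}]_t^2\le2C_0a\|f\|_1 .$$
\end{lemma}

\begin{proof}
Put $f_t=f\one_{E_t}$ and $f_{t_0/2}=0$. Summation by parts bounds the left side by
$$\sum_{t\in\T}\operatorname{Re}\langle R^L_t(f_t+f_{t/2}),f_t-f_{t/2}\rangle\le2C_0a\sum_{t\in\T}\|f_t-f_{t/2}\|_1\le2C_0a\|f\|_1 .\qedhere$$
\end{proof}

Finally we split a multiplier into scales. Fix $\pi/2<\sigma<\pi$ and $\fM$ with $\|\fM\|_{H^\infty(\Sigma_\sigma)}\le1$. Laplace inversion, along the boundary of $\Sigma_{\sigma'}\setminus\{|z|\le1/s\}$ with $\pi/2<\sigma'<\sigma$, gives
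$$\fM(\xi)=\int_0^\infty\xi e^{-s\xi}\tilde m(s)\,ds\quad(\xi>0),\qquad|\tilde m(s)|+s|\tilde m'(s)|\le C_\sigma .$$
Choose $\zeta\in C_c^\infty(1/2,2)$, $\zeta\ge0$, with $\sum_{t\in2^{\mathbb Z}}\zeta(s/t)=1$. Put $\tilde m_t(s)=\tilde m(s)\zeta(s/t)$ and
$$\fM_t(\xi)=\int_0^\infty\xi e^{-s\xi}\tilde m_t(s)\,ds=\int_0^\infty e^{-s\xi}\tilde m_t'(s)\,ds .$$
The first formula gives $|\fM_t(\xi)|\le Ct\xi e^{-t\xi/2}\le C\big((1+t\xi)^{-1}-(1+2t\xi)^{-1}\big)$. The second formula and \eqref{dom} give $|\fM_t(L)u|\le CR_t|u|$. Hence
\begin{equation}\label{two}
|\langle\fM_t(L)u,v\rangle|\le C[u]_t[v]_t,\qquad|\langle\fM_t(L)u,v\rangle|\le C\langle R_t|u|,|v|\rangle .
\end{equation}
We write
$$T=\sum_{t\in\T}\fM_t(L),\qquad\M f=\max_{t\in\T}R_t|f| .$$
As $\T$ increases to $2^{\mathbb Z}$, the operator $T$ converges strongly on $L^2$ to $\fM(L)$.

\section{Proof of main result: Theorem \ref{main}}

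We keep the setting of Section 2 until Subsection \ref{last}. Theorem \ref{main} will be deduced from the following two results.

\begin{theorem}\label{twoset}
Let $1<p<\infty$, $0<\gamma<1$ and $0<\delta\le1$. Let $E_0,F_0$ be measurable sets with $\|\one_{F_0}R_t\one_{E_0}\|_{p\to p}\le\delta$ for all $t>0$. Then
$$\|\one_{F_0}T(\one_{E_0}f)\|_p+\|\one_{F_0}\M(\one_{E_0}f)\|_p\le C\delta^{1-\gamma}\|f\|_p ,$$
where $C$ depends only on $p,\gamma,\sigma$ and $C_0$.
\end{theorem}

\begin{theorem}\label{weighted}
Let $1<p<\infty$ and $\varepsilon>0$. Let $0<w<\infty$ be a weight such that $e^{-tA}$ is uniformly bounded on $L^p(w^{1+\varepsilon}\nu)$. Then $\fM(L)$ and $f\mapsto\sup_{t>0}R_t|f|$ are bounded on $L^p(w\nu)$. Their norms depend only on that uniform bound and on $p,\varepsilon,\sigma,C_0$.
\end{theorem}

For sets $E,F$ of finite measure, define
$$\B=\B(E,F)=\sup\sum_j\langle R_{s_j}\one_{E_j},\one_{F_j}\rangle .$$
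The supremum is over finite families of disjoint sets $E_j\subset E$, disjoint sets $F_j\subset F$, and times $s_j>0$. It is symmetric in $E$ and $F$. By H\"older's inequality, for $1<r<\infty$,
\begin{equation}\label{holder}
\B\le\sup_{t>0}\|\one_FR_t\one_E\|_{r\to r}\ \nu(E)^{1/r}\nu(F)^{1/r'} .
\end{equation}
The main step is to control all scales together by $\B$.

\begin{prop}\label{key}
Let $0<\eta<1$, let $N\ge1$ be an integer, and put
$$\mathcal K=\B+2^{-N/2}\big(\nu(E)+\nu(F)\big).$$
There are $E'\subset E$ and $F'\subset F$, with $\nu(E\setminus E')\le\eta\nu(E)$ and $\nu(F\setminus F')\le\eta\nu(F)$, such that
\begin{equation}\label{keyM}
\int_F\M\one_{E'}\,d\nu+\int_E\M\one_{F'}\,d\nu\le CN^2\mathcal K
\end{equation}
and
\begin{equation}\label{keyT}
|\langle Tf,g\rangle|\le CN^5\mathcal K\qquad\text{whenever }|f|\le\one_{E'},\ |g|\le\one_{F'} .
\end{equation}
Here $C$ depends only on $\eta,\sigma$ and $C_0$.
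\end{prop}

To prove it, put $\Lambda=1280N/\eta$. For $1\le k\le N$, apply Proposition \ref{decomp} to $E$ with $\lambda=2^{-k}$, and call the resulting sets $S^k_s$, $Y^k_t$, $B^k$. Let $S^k_s=\emptyset$ for $s\notin\T$. Define
$$E'=E^0_t=E\setminus\bigcup_kB^k,\qquad E^k_t=E'\cap Y^1_t\cap\dots\cap Y^k_t,$$
$$\Delta^k_t=E^{k-1}_t\setminus E^k_t,\qquad U^k=\bigcup_{s\in\T}\widetilde{S^k_s}.$$
Then $\nu(E\setminus E')\le\eta\nu(E)$. For each $t$, the sets $\Delta^1_t,\dots,\Delta^N_t,E^N_t$ partition $E'$. The sets $E^k_t$ increase with $t$, and
\begin{equation}\label{P1}
R_t\one_{E^k_t}\le\Lambda2^{-k},\qquad0\le k\le N .
\end{equation}
Split $F\cap U^k$ into disjoint subsets of the halos $\widetilde{S^k_s}$, on which $R_s\one_{S^k_s}>2^{-k-1}$. The definition of $\B$ gives
\begin{equation}\label{P2}
\nu(F\cap U^k)\le2^{k+1}\B .
\end{equation}
Moreover $\Delta^k_t\subset\bigcup_{i\ge0}S^k_{2^it}$. We apply Lemma \ref{halo} to the terms with $i\ge5N$, noting that $2^{3k/2}2^{-5N/2}\le2^{-N}$. For arbitrary sets $W_t\subset X\setminus U^k$ this gives
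\begin{equation}\label{P3}
\sum_{t\in\T}\langle R_t\one_{\Delta^k_t},\one_{W_t}\rangle\le\sum_{i=0}^{5N-1}\sum_{t\in\T}\langle R_t\one_{S^k_{2^it}},\one_{W_t}\rangle+C2^{-N}\nu(E).
\end{equation}
The same construction for $F$ produces sets $F'$, $F^l_t$, $\Gamma^l_t$, $V^l$, corresponding to $E'$, $E^k_t$, $\Delta^k_t$, $U^k$. They satisfy \eqref{P1}--\eqref{P3} with $E$ and $F$ interchanged.

Let $f,g$ be as in \eqref{keyT}, and put $f^k_t=f\one_{\Delta^k_t}$ and $g^l_t=g\one_{\Gamma^l_t}$. Then
$$\langle Tf,g\rangle=I_1+\sum_{k,l=1}^N\big(I_2^{k,l}+I_3^{k,l}+I_4^{k,l}\big),$$
where, with all sums over $t\in\T$,
\begin{align*}
I_1&=\sum_t\langle\fM_t(L)(f\one_{E^N_t}),g\rangle+\sum_t\langle\fM_t(L)(f-f\one_{E^N_t}),g\one_{F^N_t}\rangle,\\
I_2^{k,l}&=\sum_t\langle\fM_t(L)(f^k_t\one_{V^l}),g^l_t\one_{U^k}\rangle,\\
I_3^{k,l}&=\sum_t\langle\fM_t(L)f^k_t,g^l_t\one_{X\setminus U^k}\rangle,\\
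I_4^{k,l}&=\sum_t\langle\fM_t(L)(f^k_t\one_{X\setminus V^l}),g^l_t\one_{U^k}\rangle .
\end{align*}
We first prove \eqref{keyM}, and then show that each of these terms is at most $CN^3\mathcal K$ in absolute value.

\subsection{Estimate of the maximal function}
Partition $F$ into sets $W_t$, $t\in\T$, such that $\M\one_{E'}=R_t\one_{E'}$ on $W_t$. By \eqref{P1}, $R_t\one_{E^N_t}\le\Lambda2^{-N}$ and $R_t\one_{\Delta^k_t}\le2\Lambda2^{-k}$. Hence
$$\int_F\M\one_{E'}\le\Lambda2^{-N}\nu(F)+\sum_{k=1}^N\Big(2\Lambda2^{-k}\nu(F\cap U^k)+\sum_t\langle R_t\one_{\Delta^k_t},\one_{W_t\setminus U^k}\rangle\Big).$$
By \eqref{P2}, the first term in the bracket is at most $4\Lambda\B$. For the second we use \eqref{P3}. For fixed $i$, the sets $S^k_{2^it}$ are disjoint subsets of $E$ and the sets $W_t\setminus U^k$ are disjoint subsets of $F$. So this term is at most $5N\B+C2^{-N}\nu(E)$. Summing over $k$, and then interchanging $E$ and $F$, proves \eqref{keyM}.

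\subsection{Estimate of $I_1$}
By Lemma \ref{bessel} and \eqref{P1},
$$\sum_t[f\one_{E^N_t}]_t^2\le C\Lambda2^{-N}\nu(E),\qquad\sum_t[g\one_{F^N_t}]_t^2\le C\Lambda2^{-N}\nu(F).$$
It follows also that $\sum_t[f-f\one_{E^N_t}]_t^2\le C\Lambda\nu(E)$, while $\sum_t[g]_t^2\le\nu(F)$. The first bound in \eqref{two} and the Cauchy--Schwarz inequality give
$$|I_1|\le C\Lambda2^{-N/2}\big(\nu(E)\nu(F)\big)^{1/2}\le CN\mathcal K .$$

\subsection{Estimate of $I_2$}
Write $\one_{\Delta^k_t}=\one_{E^{k-1}_t}-\one_{E^k_t}$ and apply Lemma \ref{bessel} to $f\one_{V^l}$. With \eqref{P1} and \eqref{P2} we obtain
$$\sum_t[f^k_t\one_{V^l}]_t^2\le C\Lambda2^{-k}\nu(E\cap V^l)\le C\Lambda2^{l-k}\B .$$
In the same way, $\sum_t[g^l_t\one_{U^k}]_t^2\le C\Lambda2^{k-l}\B$. The powers of $2$ cancel in the product, so \eqref{two} gives $|I_2^{k,l}|\le C\Lambda\B\le CN\mathcal K$.

\subsection{Estimates of $I_3$ and $I_4$}
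We use the second bound in \eqref{two}, and \eqref{P3} with $W_t=F'\setminus U^k$. This gives
\begin{align*}
|I_3^{k,l}|&\le C\sum_{i=0}^{5N-1}\sum_t\langle\one_{S^k_{2^it}},R_t\one_{F'}\rangle+C2^{-N}\nu(E)\\
&\le CN\int_E\M\one_{F'}+C2^{-N}\nu(E).
\end{align*}
By \eqref{keyM}, this is at most $CN^3\mathcal K$. Since $R_t$ is symmetric, the same argument with $E$ and $F$ interchanged applies to $I_4^{k,l}$. Proposition \ref{key} is proved.

\subsection{Proof of Theorem \ref{twoset}}
Let $S$ denote either $T$ or a linearisation $\sum_t\one_{X_t}R_t$ of $\M$, where $(X_t)_{t\in\T}$ is a partition of $X$. The operators $R_t$ are contractions on $L^1$ and $L^\infty$. By the Riesz--Thorin theorem there is $\beta=\beta(p,\gamma)>0$ such that $|1/r-1/p|\le2\beta$ implies $1<r<\infty$ and
$$\|\one_{F_0}R_t\one_{E_0}\|_{r\to r}\le\delta^{1-\gamma/2},\qquad t>0.$$
Fix $q$ with $1/q=1/p\pm\beta$. Let $\mathcal N$ be the best constant in
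$$|\langle Sf,g\rangle|\le\mathcal N\,\nu(E)^{1/q}\nu(F)^{1/q'},\qquad|f|\le\one_E,\ |g|\le\one_F,$$
where $E\subset E_0$ and $F\subset F_0$ have finite positive measure. It is finite because $\T$ is finite.

Given $E$ and $F$, let $Q\ge1$ be the ratio of the larger of their measures to the smaller, and put $\Pi=\nu(E)^{1/q}\nu(F)^{1/q'}$. In \eqref{holder} take $1/r=1/q+\beta$ if $\nu(E)\le\nu(F)$, and $1/r=1/q-\beta$ otherwise. Then
$$\B\le\delta^{1-\gamma/2}Q^{-\beta}\Pi,\qquad\nu(E)+\nu(F)\le2Q\Pi .$$
Choose $N=\lceil4\log_2(2Q/\delta)\rceil$. Then $\mathcal K\le2\delta^{1-\gamma/2}Q^{-\beta}\Pi$, and therefore $N^5\mathcal K\le C\delta^{1-\gamma}\Pi$.

Fix $\eta$ with $\eta^{1/q}+\eta^{1/q'}\le1/2$. We use Proposition \ref{key} on $E'\times F'$, and the definition of $\mathcal N$ on $(E\setminus E')\times F$ and $E'\times(F\setminus F')$. This gives $\mathcal N\le C\delta^{1-\gamma}+\mathcal N/2$.

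Thus $\one_{F_0}S\one_{E_0}$ maps $L^{q,1}$ to $L^{q,\infty}$, with norm at most $C\delta^{1-\gamma}$, for two exponents $q$ on either side of $p$. Real interpolation completes the proof. \qed

\subsection{Proof of Theorem \ref{weighted}}
Let $\Omega_i=\{2^i\le w^{1/p}<2^{i+1}\}$ for $i\in\mathbb Z$. The hypothesis passes from the semigroup to $R_t$, so
$$\|\one_{\Omega_i}R_t\one_{\Omega_j}\|_{L^p(\nu)\to L^p(\nu)}\le\min\{1,\,C2^{-(1+\varepsilon)(i-j)}\}.$$
Apply Theorem \ref{twoset} with $(1+\varepsilon)(1-\gamma)=1+\varepsilon/2$. For $S=T$ or $S=\M$ we obtain
$$\|\one_{\Omega_i}S(\one_{\Omega_j}f)\|_{L^p(w\nu)}\le C\min\{2^{i-j},\,2^{-\varepsilon(i-j)/2}\}\,\|\one_{\Omega_j}f\|_{L^p(w\nu)} .$$
Young's inequality on $\ell^p(\mathbb Z)$ shows that $S$ is bounded on $L^p(w\nu)$, uniformly in $\T$. Now let $\T$ increase to $2^{\mathbb Z}$ and use Fatou's lemma. For the maximal operator, dyadic times suffice because $R_t\le2R_s$ when $t\le s\le2t$. \qed

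\subsection{Completion of the proof}\label{last}
We return to the setting of Theorem \ref{main}. Replacing $H$ by $\alpha H$, we may assume $\alpha=1$.

\emph{The ground state transform.} Fix $\kappa>0$ and a strictly positive $\omega\in L^2(\mu)$, and put $\phi=(H+\kappa)^{-1}\omega$. Then $\phi>0$ a.e. Indeed, if $\phi=0$ on a set $Z$ of finite measure, then $\langle\omega,(H+\kappa)^{-1}\one_Z\rangle=0$, which forces $\one_Z=0$. Also
$$e^{-t(H+\kappa)}\phi=\int_t^\infty e^{-s(H+\kappa)}\omega\,ds\le\phi .$$
Hence $A=\phi^{-1}(H+\kappa)\phi$ is self-adjoint on $L^2(\nu)$, where $\nu=\phi^2\mu$, and its semigroup is sub-Markovian. The operator $\phi^{-1}(L+\kappa)\phi$ satisfies \eqref{dom}. For every $r$, the map $f\mapsto f/\phi$ is an isometry from $L^r(\mu)$ onto $L^r(\phi^{r-2}\nu)$.

In particular, $e^{-tA}$ is bounded by $K$ on $L^{p_0}(\phi^{p_0-2}\nu)$. By Jensen's inequality it is bounded by $\max\{1,K\}$ on $L^p(\phi^{p_0-2}\nu)$ for all $p\ge p_0$. For $p_0<p<2$, put $w=\phi^{p-2}$ and $1+\varepsilon=(2-p_0)/(2-p)$. Then $w^{1+\varepsilon}=\phi^{p_0-2}$, so the hypothesis of Theorem \ref{weighted} holds. By symmetry, $e^{-tA}$ is also uniformly bounded on $L^{p'}((w^{1-p'})^{1+\varepsilon}\nu)$, and $w^{1-p'}=\phi^{p'-2}$. So the hypothesis holds for $p'$ as well. For $p=2$ it is trivial.

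Consequently, for $p_0<p<p_0'$ and $\sigma>\pi/2$,
$$\|\fM(L+\kappa)f\|_p\le C\|\fM\|_{H^\infty(\Sigma_\sigma)}\|f\|_p,\qquad\Big\|\sup_{t>0}(1+t(H+\kappa))^{-1}|f|\Big\|_p\le C\|f\|_p,$$
with constants independent of $\kappa$ and $\phi$. The projection $P=\lim_{t\to\infty}e^{-tL}$ onto the kernel of $L$ is bounded on $L^p$. As $\kappa\to0$, we have $\fM(L+\kappa)(I-P)f\to\fM(L)f$ in $L^2$. By Fatou's lemma, both estimates hold with $\kappa=0$.

\emph{The angle.} We interpolate with $L^2$, as Cowling did in \cite{Co}. By duality, assume $p<2$. Choose $p_1\in(p_0,p)$, $\sigma\in(\pi/2,\pi)$ and $\theta'<\theta$ such that
$$\vartheta\sigma<\theta',\qquad\text{where }\vartheta=\frac{1/p-1/2}{1/p_1-1/2}.$$
Let $\|\fM\|_{H^\infty(\Sigma_\theta)}\le1$ and $G(x)=\fM(e^x)$. Choose $\varphi$ with $\hat\varphi\in C_c^\infty(-1,1)$ and $\sum_j\hat\varphi(\cdot-j)=1$, and put $G_j=G*(e^{ij\,\cdot}\varphi)$. Shifting the contour gives $|G_j|\le Ce^{-\theta'|j|}$ on $\mathbb R$, and $G=\sum_jG_j$.

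Since $G_j$ is entire of exponential type at most $|j|+1$, we have $|G_j|\le Ce^{(\sigma-\theta')|j|}$ on the strip $|\operatorname{Im}x|<\sigma$. Thus $(G_j\circ\log)(L)$ has norm at most $Ce^{-\theta'|j|}$ on $L^2$ and at most $Ce^{(\sigma-\theta')|j|}$ on $L^{p_1}$. Its norm on $L^p$ is then at most $Ce^{(\vartheta\sigma-\theta')|j|}$. Summing over $j$ proves \eqref{calc}.

\emph{The heat maximal operator.} The Mellin transform of $e^{-\xi}-(1+\xi)^{-1}$ is $\Gamma(z)-\pi/\sin\pi z$, which is $O(e^{-\pi|z|/2})$ on the imaginary axis. By Mellin inversion,
$$\sup_{t>0}e^{-tH}|f|\le\sup_{t>0}(1+tH)^{-1}|f|+C\int_{\mathbb R}e^{-\pi|s|/2}\big|H^{is}|f|\big|\,ds .$$
The calculus just proved, applied with $L=H$, gives $\|H^{is}\|_{p\to p}\le Ce^{\theta|s|}$ for some $\theta<\pi/2$. So the right side has $L^p$ norm at most $C\|f\|_p$. Since $|e^{-tL}f|\le C_0e^{-tH}|f|$, Theorem \ref{main} is proved. \qed

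\section{Sharpness: proof of Theorem \ref{sharp}}

\subsection{Positive projections on a tree}
Fix $0<\rho<1$ and $n\ge1$. Consider the rooted binary tree with $n$ generations below the root. Number its vertices $1,\dots,J$ in depth-first order: first a vertex, then its left subtree, then its right subtree. Write $|v|$ for the depth of $v$, $v^-$ for its parent, and $e_v$ for the corresponding basis vector.

Let $Q_j$ be the matrix that fixes $e_v$ for $v\ne j$ and sends $e_j$ to $\rho\sum_{v^-=j}e_v$. This sum is $0$ if $j$ is a leaf. Put $P_0=I$ and $P_j=Q_jP_{j-1}$. By induction, $P_je_u=e_u$ for $u>j$, while for $u\le j$,
$$P_je_u=\sum_{\substack{v\text{ a descendant of }u\\v^-\le j<v}}\rho^{|v|-|u|}e_v .$$
So $P_j$ is a positive projection onto the span of $\{e_v:v>j\}$. Moreover $P_jP_k=P_{\max\{j,k\}}$ and $P_J=0$.

Every subtree is an interval in our numbering. Hence $v^-\le j<v$ forces $v^-$ to be $j$ or an ancestor of $j$, and there are at most two such $v$ at each depth. All row and column sums of $P_j$ are therefore at most $2/(1-\rho)$. The same bound holds for its norm on every $\ell^p$.

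Let $b=2$ for even $n$ and $b=3$ for odd $n$. Put $\lambda_j=b^{J-j}$ and $A_n=\sum_{j=1}^J\lambda_j(P_{j-1}-P_j)$. For any function $\varphi$,
\begin{equation}\label{abel}
\varphi(A_n)=\varphi(\lambda_1)I+\sum_{j=1}^{J-1}\big(\varphi(\lambda_{j+1})-\varphi(\lambda_j)\big)P_j .
\end{equation}
In particular the off-diagonal entries of $A_n$ are non-positive, so $e^{-tA_n}$ is positive. Also
\begin{equation}\label{BV}
\|\varphi(A_n)\|_{\ell^p\to\ell^p}\le\frac2{1-\rho}\Big(\sup|\varphi|+\int_0^\infty|\varphi'|\Big),\qquad1\le p\le\infty .
\end{equation}
For $\varphi(\xi)=e^{-z\xi}$ the bracket equals $1+|z|/\operatorname{Re}z$.

There are $2^{n-1}$ left leaves $v$, and each satisfies $v=v^-+1$. For these, \eqref{abel} gives
\begin{equation}\label{leaf}
(\varphi(A_n)e_1)(v)=\rho^n\big(\varphi(\lambda_v)-\varphi(b\lambda_v)\big).
\end{equation}
With $t_v=1/(b\lambda_v)\le1$, we obtain
\begin{equation}\label{low}
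(e^{-t_vA_n}e_1)(v)\ge\rho^n/5,\qquad|(A_n^{is}e_1)(v)|=\rho^n|b^{is}-1| .
\end{equation}
For $s\ne0$, at least one of $2^{is}$ and $3^{is}$ differs from $1$.

To prove (ii), take $\rho>2^{-1/2}$ and $A=\bigoplus_n\lambda_1^{-1}A_n$, where $\lambda_1$ is the largest eigenvalue of $A_n$. The uniform bounds follow from \eqref{BV}. The unboundedness on $\ell^2$ follows from \eqref{low}, since $\rho^n2^{n/2}\to\infty$.

\subsection{Symmetrisation}
To prove (i), choose $2^{1/2-1/p_0}<\rho<1$. For large $\kappa$, put $\mu(v)=\kappa^{|v|}$ and $\tau=\kappa^{1/2-1/p_0}$. An off-diagonal entry $A_n(v,u)$ vanishes unless $u$ is an ancestor of $v$. For each such pair define
$$\widetilde A_n(u,v)=\tau^{2(|v|-|u|)}A_n(v,u),$$
and let the other entries of $\widetilde A_n$ be those of $A_n$. Put $H_n=\mu^{-1/p_0}\widetilde A_n\mu^{1/p_0}$.

The matrix $\mu^{1/2}H_n\mu^{-1/2}$ has entries $\tau^{|u|-|v|}\widetilde A_n(u,v)$, so it is real and symmetric. Thus $H_n$ is self-adjoint on $L^2(\mu)$. Its off-diagonal entries are non-positive, so its semigroup is positive. On $L^{p_0}(\mu)$ it is isometrically equivalent to $\widetilde A_n$ on $\ell^{p_0}$.

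As $\kappa\to\infty$ we have $\tau\to0$ and $\widetilde A_n\to A_n$. The eigenvalues of $A_n$ are simple, so the eigenvalues and spectral projections of $\widetilde A_n$ converge to those of $A_n$. We can therefore fix $\kappa=\kappa_n$ with the following properties.

$\bullet$ The eigenvalues of $\widetilde A_n$, which are real, are positive and in the same order as the $\lambda_j$.

$\bullet$ The $\ell^{p_0}$ operator distances from its spectral projections to the $P_{j-1}-P_j$ have sum at most $1$.

$\bullet$ The entries in \eqref{low} change by at most $\rho^n/(10n)$, for all left leaves $v$ and all $|s|\le n$.

By the first two properties, \eqref{BV} holds for $\widetilde A_n$ on $\ell^{p_0}$, with the constant increased by $1$. Hence $H=\bigoplus_nH_n$ is non-negative and self-adjoint, with a positive semigroup that is uniformly bounded on $L^{p_0}$ in every $\Sigma_\theta$, $\theta<\pi/2$.

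Let $f_n$ be the indicator of the root of the $n$-th tree, so that $\|f_n\|_{p_0}=1$. All leaves of this tree have measure $\kappa_n^n$, and
$$(e^{-t_vH}f_n)(v)\ge\rho^n\kappa_n^{-n/p_0}/10$$
at each left leaf $v$. It follows that
$$\Big\|\sup_{t>0}e^{-tH}f_n\Big\|_{L^{p_0,\infty}}\ge c\,(2^{1/p_0}\rho)^n\longrightarrow\infty .$$
For fixed $s\ne0$, the same lower bound holds for $H^{is}f_n$, with $c=c(s)$, for all large $n$ of a suitable parity.

Finally, let $p_0>1$. By Weis's theorem \cite{We}, maximal regularity on $L^{p_0}$, even on a finite time interval, implies
$$\Big\|\Big(\sum_j|e^{-t_jH}g_j|^2\Big)^{1/2}\Big\|_{p_0}\le C\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{p_0},\qquad0<t_j\le1 .$$
By duality, maximal regularity on $L^{p_0'}$ implies the same inequality. Take the $2^{n-1}$ times $t_v$, and let every $g_j$ equal $f_n$. We get $C\ge c\,(2^{1/p_0-1/2}\rho)^n$, which is impossible for large $n$. This proves Theorem \ref{sharp}. \qed

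\begin{remark}
For the operator $A$ in (ii), \eqref{abel} shows that $I-A$ is positive and power bounded on every $\ell^p$. Its Abel means are the resolvents $(1+tA)^{-1}$, whose maximal operator is unbounded on $\ell^2$ by \eqref{leaf}. So the dominated ergodic theorem, which we understand to be asserted in \cite{Br} for all positive Ces\`aro bounded operators on $L^p$, does not hold in that generality. In particular it offers no shortcut to the maximal estimate in Theorem \ref{main}.
\end{remark}

\end{document}
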